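\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\V}{\mathsf{Vol}}
\newcommand{\cut}{\backslash\!\backslash}
\newcommand{\Z}{\mathbb{Z}}

\title{Dynamic Search-Optimality in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time online algorithm that chooses a binary search tree (BST) before each access, so that the total depth of the accessed keys is $O(\OPT+n)$. Here $\OPT$ is the cost of the best offline dynamic BST on $n$ keys. This guarantee, called \emph{dynamic search-optimality}, was previously known only for a computationally inefficient algorithm [Blum, Chawla and Kalai, SODA'02], and the best published efficient algorithms lose a factor of $O(\log\log n)$. As a corollary, every permutation can be sorted in polynomial time with $O(\OPT)$ comparisons.

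Both results come from a new lower bound on $\OPT$, the \emph{Split} bound, which is computed by repeatedly cutting a planar graph along a shortest path. To prove it, we attach a 3-manifold to the access sequence and apply a lossless direct-sum inequality for its volume once per access.
\end{abstract}

\section{Introduction}

A direct-sum inequality compares the complexity of an object with the total complexity of its parts. Its leading coefficient determines how it can be used. An inequality that loses a constant factor survives only a few applications, whereas one with coefficient exactly $1$ can be iterated at will. Jiang, Lecomte, Weinstein and Yingchareonthawornchai~\cite{JLWY} exploited this distinction in the BST model: they proved direct-sum theorems with coefficient $1$ for Wilber's bounds~\cite{Wil}, and iterated them to amplify hardness.

Here we iterate a lossless inequality for a different purpose, the analysis of an online algorithm. Let $\OPT(X)$ be the least cost at which a dynamic BST can serve a sequence $X\in[n]^m$ that it knows in advance. The dynamic optimality conjecture of Sleator and Tarjan~\cite{ST} implies that an online BST can match $\OPT(X)$ up to a constant factor. Such a tree has two tasks. It must decide which keys belong near the root, and it must bring them there with few rotations.

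\textbf{Dynamic Search-Optimality.}
Blum, Chawla and Kalai~\cite{BCK} isolated the first task. In their model the online algorithm picks an arbitrary BST $T_t$ after seeing $X_1,\dots,X_{t-1}$, and pays only the depth of $X_t$ in $T_t$. The benchmark is still $\OPT(X)$. They achieved a constant ratio by predicting the next access from a probability distribution over all offline executions. As they point out, this algorithm is computationally inefficient. To our knowledge, it has remained open whether a polynomial-time algorithm can achieve a constant ratio.

\textbf{Efficient Algorithms and Known Lower Bounds.}
The best published ratio for an efficient algorithm is $O(\log\log n)$, with or without free rotations. Tango trees~\cite{DHIP} achieve it by charging their cost to Wilber's Alternation bound. Neither of Wilber's bounds can certify a better ratio for a dynamic BST: the Alternation bound can be smaller than $\OPT$ by a factor $\Omega(\log\log n)$~\cite{LW,JLWY}, and so can the Funnel bound~\cite{CQW}.

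\subsection{Our Results}

We settle the question of efficient search-optimality.

\begin{theorem}[Efficient Search-Optimality]\label{thm:search}
There is a deterministic online algorithm that computes a BST $T_t$ on $[n]$ before each access, in $O(n\log n)$ time per access, such that for every $X\in[n]^m$,
\[
\sum_{t=1}^m \operatorname{depth}_{T_t}(X_t)=O(\OPT(X)+n).
\]
\end{theorem}

The same algorithm can guide an insertion sort.

\begin{theorem}[Sorting]\label{thm:sort}
There is a deterministic $O(n^2\log n)$-time algorithm that sorts $n$ distinct elements with $O(\OPT(\pi))$ comparisons, where $\pi$ is the sequence of their ranks.
\end{theorem}

The algorithm maintains a planar graph with the keys on its boundary. It serves an access by cutting the graph open along a shortest path to the key and filling the slit with three new vertices. We write $\Split(X)$ for the total number of inner vertices on these paths (Definition~\ref{def:bound}). Our main technical result is that this is a lower bound in the BST model.

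\begin{theorem}[The Split Bound]\label{thm:split}
For every $X\in[n]^m$, $\Split(X)=O(\OPT(X)+n)$.
\end{theorem}

\textbf{The Role of Direct Sums.}
We drill one tunnel per access through a ball. An offline execution triangulates the resulting manifold, so its volume, suitably defined, is $O(\OPT(X)+n)$. Each step of the online algorithm corresponds to cutting the manifold along a disk, which removes one tunnel. After $m$ cuts we are left with a hyperbolic polyhedron of volume $\Omega(\Split(X))$. The two estimates are linked by a direct-sum inequality: the pieces produced by a cut have at most the volume of the whole. We apply it $m$ times, so as in~\cite{JLWY} it is essential that its coefficient is $1$. We derive the inequality from a theorem of Agol, Storm and Thurston~\cite{AST}.

\textbf{Remark.}
Theorem~\ref{thm:search} does not bound the number of rotations between $T_t$ and $T_{t+1}$, so it does not prove the dynamic optimality conjecture. We do not know whether $\OPT(X)=O(\Split(X)+n)$.

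\subsection{Further Related Work}

Splay trees were recently shown to be $(\log\log n)^{1+o(1)}$-competitive~\cite{CHH}. For Greedy, Lewenstein~\cite{Lew} proved a ratio of $O(\log\log n)$, improving on~\cite{GPSW}. Iacono~\cite{Iac} surveys the earlier literature. For sorting, $O(\OPT(\pi))$ comparisons can be achieved inefficiently by combining the counting argument of~\cite{BCK} with Fredman's theorem~\cite{Fre}. Efficient algorithms were known within a factor $O(\log\log n)$~\cite{BD}, and linear time is known for pattern-avoiding inputs~\cite{Opl}.

Sleator, Tarjan and Thurston~\cite{STT} introduced the view of rotations as tetrahedra, and used hyperbolic volume to bound the rotation distance between two trees. Brock~\cite{Bro} related volume to similar moves on surfaces. Inoue~\cite{Ino} used~\cite{AST} to decompose right-angled polyhedra without increasing their volume. Our splitting operation is reminiscent of Greedy, and the amortization in Section~\ref{sec:alg} is the familiar one behind split trees~\cite{DHIKP}.

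\subsection{Paper Organization}

Section~\ref{sec:prelim} defines the Split bound and states the results from topology that we use. Section~\ref{sec:clean} shows that splitting preserves a condition on short cycles, and Section~\ref{sec:cut} proves the direct-sum inequality. Section~\ref{sec:lower} combines the two to prove Theorem~\ref{thm:split}. Theorems~\ref{thm:search} and~\ref{thm:sort} are proved in Section~\ref{sec:alg}.

\section{Preliminaries}\label{sec:prelim}

We assume $n\ge2$. Logarithms are binary, and the root of a tree has depth $1$. In the BST model each access starts with a pointer at the root and must visit the requested key. It costs $1$ plus the number of pointer moves and rotations. The offline algorithm chooses its initial tree. Note that $m\le\OPT(X)=O(m\log n)$.

\subsection{The Split bound}

\begin{definition}[clean disk]
A \emph{triangulated disk} is a simple plane graph whose inner faces are triangles and whose outer face is bounded by a cycle, the \emph{boundary}. An \emph{ear} is a boundary vertex of degree $3$. A \emph{cusp} is a non-boundary vertex of degree $4$, and its \emph{link} is the cycle of its neighbors. The disk is \emph{clean} if
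\begin{itemize}
\item[(C1)] the boundary is an induced cycle of length at least $5$;
\item[(C2)] every 3-cycle bounds an inner face;
\item[(C3)] every induced 4-cycle is the link of a cusp.
\end{itemize}
We write $|G|$ for the number of vertices of $G$.
\end{definition}

\begin{definition}[tight path]
A path in a clean disk is \emph{tight} if it is a shortest path between its ends, has the most cusps among such paths, and has no ear as an inner vertex.
\end{definition}

Tight paths always exist. A shortest path through an ear must use both boundary edges at the ear. We can then replace the ear by its third neighbor, which is not on the boundary by (C1), without losing a cusp.

\begin{definition}[splitting]
Let $P=(p_0,\dots,p_{k+1})$ be a tight path between boundary vertices $u=p_0$ and $v=p_{k+1}$, with $k\ge2$. To \emph{split along $P$}, do the following.
\begin{enumerate}
\item Cut the plane along $P$. Each inner vertex $p_i$ becomes two copies $p_i^L,p_i^R$, and $P$ becomes two $u$--$v$ paths $P^L,P^R$. Every other edge at $p_i$ stays with the copy on its side.
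\item In the new face between $P^L$ and $P^R$, add a vertex $w^L$ adjacent to all of $P^L$, a vertex $w^R$ adjacent to all of $P^R$, and a vertex $r$ adjacent to $u,w^L,v,w^R$.
\end{enumerate}
We call $w^L,w^R$ the \emph{walls}. If $p_i$ was on the boundary, its name passes to the copy that remains on the boundary.
\end{definition}

\begin{definition}[Split bound]\label{def:bound}
Let $G_0$ be the disk with boundary
\[
(a,\;1,2,\dots,n,\;b,\;u_{m+1},u_m,\dots,u_0)
\]
and two further adjacent vertices $c,c'$, where $c$ is adjacent to $a$, $b$ and every $u_i$, and $c'$ is adjacent to $a$, $b$ and every key. For $t=1,\dots,m$, obtain $G_t$ by splitting $G_{t-1}$ along a tight path $P_t$ from $u_t$ to $X_t$. If $P_t$ has $k_t$ inner vertices, then
\[
\Split(X):=\sum_{t=1}^m k_t,\qquad\text{so that}\qquad |G_m|=\Split(X)+n+4m+6.
\]
\end{definition}

Section~\ref{sec:clean} shows that this process is well defined. All our statements hold for every choice of the tight paths.

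\subsection{Volumes of 3-manifolds}

All 3-manifolds are compact and orientable, and they may be disconnected. For a surface $\Sigma\subset M$, we write $M\cut\Sigma$ for $M$ cut along $\Sigma$, and $\mathcal D(M\cut\Sigma)$ for its double along the copies of $\Sigma$. If $\partial M$ is empty or consists of tori, $\|M\|$ denotes the simplicial volume of $M$. Let $v_3\approx1.01$ and $v_8\approx3.66$ be the volumes of the regular ideal hyperbolic tetrahedron and octahedron.

\begin{fact}[properties of simplicial volume; see {\cite{Gro} and \cite[Chapter 6]{Thu}}]\label{fact:norm}\leavevmode
\begin{enumerate}
\item[(a)] $\|M\|$ is additive over components and multiplicative under finite covers. If $M$ is closed, $\|M\|$ is at most the number of tetrahedra in any triangulation.
\item[(b)] If $M$ is Seifert fibered then $\|M\|=0$. If its interior is complete hyperbolic of finite volume $V$, then $\|M\|=V/v_3$.
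\item[(c)] If $T$ is a union of disjoint tori then $\|M\|\le\|M\cut T\|$, with equality if the tori are $\pi_1$-injective.
\end{enumerate}
\end{fact}

We also use the standard fact that gluing aspherical manifolds along $\pi_1$-injective aspherical boundary components gives an aspherical manifold.

\begin{theorem}[Agol, Storm and Thurston {\cite[Corollary 2.2 and Theorem 9.1]{AST}}]\label{thm:ast}
Let the interior of $M$ be complete hyperbolic of finite volume. Let $\Sigma\subset M$ be a properly embedded two-sided surface whose components are $\pi_1$-injective and are neither spheres nor boundary-parallel. Then $\|\mathcal D(M\cut\Sigma)\|\le2\|M\|$.
\end{theorem}

\begin{theorem}[Andreev; Atkinson. See {\cite[Theorems 2.1 and 2.4]{Atk}}]\label{thm:andreev}
Let $\mathcal P$ be a cell decomposition of the sphere with a 3-connected graph, at least six faces, $N_3$ vertices of degree $3$, $N_4$ vertices of degree $4$, and no other vertices. Suppose that
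\begin{enumerate}
\item[(i)] if $F,F',F''$ are faces such that $F\cap F'$ and $F'\cap F''$ are edges with no common endpoint, then $F\cap F''=\emptyset$;
\item[(ii)] every 4-cycle of the dual graph has two edges on a common dual cell.
\end{enumerate}
Then $\mathcal P$ is realized by a right-angled hyperbolic polyhedron whose ideal vertices are those of degree $4$. Its volume is finite and at least $(N_3+4N_4-8)v_8/32$.
\end{theorem}

We measure a manifold with boundary by reflecting it in its faces, as in~\cite{Dav}.

\begin{definition}[faced manifold]
A \emph{faced manifold} is a 3-manifold $Q$ whose boundary is divided into connected \emph{faces} by a trivalent graph, possibly with extra circles, which we also call edges. The two sides of each edge must lie in different faces, and these faces are called \emph{adjacent}.
\end{definition}

\begin{definition}[volume]
Let $Q$ have $f$ faces, and let $(e_F)$ be the standard basis of $\Z_2^f$, indexed by the faces. Let $M(Q)$ be the quotient of $Q\times\Z_2^f$ by the identifications $(q,g)\sim(q,g+e_F)$ for $q\in F$. This is a closed 3-manifold, oriented using the parity of $g$. Define
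\[
\V(Q):=\|M(Q)\|/2^f.
\]
We call $Q$ \emph{good} if every component of $M(Q)$ is aspherical.
\end{definition}

\section{Effect of Splitting on Clean Disks}\label{sec:clean}

\begin{theorem}[splitting preserves cleanness]\label{thm:clean}
Let $G$ be a clean disk, and let $P=(p_0,\dots,p_{k+1})$ be a tight path between boundary vertices $u,v$, with $k\ge2$. Then the disk $G'$ obtained by splitting along $P$ is clean.
\end{theorem}

\subsection{Cusps and tight paths}

\begin{lemma}\label{lem:cusp}
In a clean disk:
\begin{enumerate}
\item[(a)] links of cusps are induced, no two cusps are adjacent, and no cusp lies on an induced 4-cycle;
\item[(b)] if a cusp $z$ is adjacent to vertices $p_i$ and $p_{i+2}$ of a tight path, then $z=p_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A chord of a link would form with the cusp a 3-cycle that is not a face. Next, suppose that $z,z'$ are adjacent cusps, with links $(z',p,y,q)$ and $(z,p,y',q)$. Since links are induced, $y\ne y'$ and $p,q$ are not adjacent. The cycle $(p,y,q,y')$ encloses two vertices, so it is not a link, and (C3) forces the edge $yy'$. By (C2), $pyy'$ and $qyy'$ are inner faces. With the six faces at $z$ and $z'$ they form a sphere, which is impossible in a disk. The last claim follows because every vertex of an induced 4-cycle is adjacent to a cusp.

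(b) Otherwise $(p_i,z,p_{i+2},p_{i+1})$ is a 4-cycle. By (a) it has a chord, which must be $zp_{i+1}$. So $p_{i+1}$ is not a cusp, and replacing it by $z$ gives a shortest path with more cusps.
\end{proof}

\subsection{Classifying the short cycles}

\begin{proof}[Proof of Theorem~\ref{thm:clean}]
Call the vertices of $G'$ other than $w^L,w^R,r$ \emph{old}. The graph on the old vertices projects to $G$. Each face of $G$, and each edge not on $P$, has exactly one lift. We use that $P$ is induced, and two observations.
\begin{itemize}
\item[(O1)] The two copies of an inner vertex of $P$ are not adjacent, and they have at most one common neighbor. Indeed, only $u$ (for $p_1$) and $v$ (for $p_k$) can be one, and $k\ge2$.
\item[(O2)] A cycle of $G$ with at most one edge on $P$ has at most one lift, because each of its vertices is incident to a cycle edge with a unique lift.
\end{itemize}
Condition (C1) is inherited from $G$. For (C2), the neighbors of each of $w^L,w^R,r$ form an induced cycle, so every 3-cycle through one of them is a face. An old 3-cycle projects to a face of $G$, and by (O2) it is the lift of that face.

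For (C3), let $Z$ be an induced 4-cycle of $G'$. The common neighbors of $u,v$ are $w^L,w^R,r$, since $k\ge2$. The common neighbors of $w^L,w^R$ are $u,v,r$. So $Z$ avoids $r$, and if $Z$ contains both walls then it is the link of $r$. Two cases remain.

\emph{Case 1: $Z$ contains exactly one wall, say $w^L$.}
Then $Z=(w^L,p_i^L,y,p_j^L)$, where $p_0^L=u$, $p_{k+1}^L=v$, $j\ge i+2$, and $y$ is old and not on $P^L$. As $P$ is a shortest path, $j=i+2$. An inner vertex of $P^R$ has at most one neighbor on $P^L$, so $y$ is a vertex of $G$ outside $P$.

If the cycle $(p_i,p_{i+1},p_{i+2},y)$ were induced in $G$, it would be the link of a cusp, contradicting Lemma~\ref{lem:cusp}(b). So $y$ is adjacent to $p_{i+1}$, and $p_ip_{i+1}y$ and $p_{i+1}p_{i+2}y$ are faces. These two faces fill one side of $P$ at $p_{i+1}$. It is the left side, since at least one of $p_i,p_{i+2}$ is an inner vertex of $P$, and its edge to $y$ went to the left copy. Hence $p_{i+1}^L$ is a cusp with link $Z$.

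\emph{Case 2: all vertices of $Z$ are old.}
By (O1), $Z$ projects to a 4-cycle $(y_1,y_2,y_3,y_4)$ of $G$. We first show that this cycle is induced. Suppose that $y_1y_3$ is a chord, so that $y_1y_2y_3$ and $y_1y_4y_3$ are faces.
\begin{itemize}
\item Suppose that $y_1y_3$ is on $P$. Then $y_2,y_4\notin P$, and the two faces lie on opposite sides of $P$. One of $y_1,y_3$ is an inner vertex of $P$, and its edges to $y_2$ and $y_4$ go to different copies. So the cycle has no lift.
\item Suppose that $y_1y_3$ is not on $P$. Its lift is not a chord of $Z$, so we may assume that it uses a different copy of $y_1$ than $Z$ does. The lifts of the two faces use that other copy too. Thus $y_1y_2$ and $y_1y_4$ each have two lifts and lie on $P$, and therefore $y_3\notin P$. The edges $y_2y_3$ and $y_4y_3$ then have unique lifts, so $Z$ and the two faces use the same copies of $y_2$ and $y_4$. These are two common neighbors of the copies of $y_1$, contradicting (O1).
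\end{itemize}
So the projection is induced, and it is the link of a cusp $z$ of $G$.

If $z\in P$, then $z$ is an inner vertex, and $P$ contains, say, $y_1,z,y_3$. One of $y_1,y_3$ is an inner vertex, and its edges to $y_2$ and $y_4$ lie on opposite sides of $P$. Again the cycle has no lift. So $z\notin P$. By Lemma~\ref{lem:cusp}(b), $P$ does not contain two opposite vertices of the link, so it contains at most one of its edges. By (O2), $Z$ is the link of $z$ in $G'$.
\end{proof}

\textbf{The Split bound is well defined.}
The disk $G_0$ satisfies (C1) and (C2) and has no induced 4-cycle, so it is clean. The vertex $u_t$ starts as an ear, so it lies on none of $P_1,\dots,P_{t-1}$. In $G_{t-1}$ it is therefore still an ear, adjacent to copies of $u_{t-1},c,u_{t+1}$. Copies of two vertices of $G_0$ can be adjacent only if the originals are. Hence $u_t$ has distance at least $3$ from every key, that is, $k_t\ge2$. By Theorem~\ref{thm:clean} and induction, every $G_t$ is clean.

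\section{Effect of Cutting on Volume}\label{sec:cut}

\begin{definition}[admissible disk]
A properly embedded disk $D$ in a faced manifold $Q$ is \emph{admissible} if $\partial D$ avoids the vertices, crosses edges transversally, and passes in turn through $q\ge5$ distinct faces that form an induced cycle in the adjacency graph of $Q$. The faces of $Q\cut D$ are the two copies of $D$ and the pieces of the faces of $Q$.
\end{definition}

\begin{theorem}[superadditivity of volume]\label{thm:cut}
Let $D$ be an admissible disk in $Q$. If $Q\cut D$ is good, then $Q$ is good and
\[
\V(Q)\ge\V(Q\cut D).
\]
\end{theorem}

When $D$ separates $Q$ into $Q'$ and $Q''$, this reads $\V(Q)\ge\V(Q')+\V(Q'')$. We will use it for disks that do not separate. The proof needs a routine extension of Theorem~\ref{thm:ast}, which we verify in Appendix~\ref{app}.

\begin{lemma}\label{lem:jsj}
Let $M$ be closed and aspherical. Let $\Sigma\subset M$ be a closed two-sided surface whose components are $\pi_1$-injective and have negative Euler characteristic. Then $\|\mathcal D(M\cut\Sigma)\|\le2\|M\|$.
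\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $Q$ have $f$ faces and $Q\cut D$ have $f'$ faces. The copies of $D$ in $M:=M(Q)$ form a closed two-sided surface $\Sigma$.

\emph{The surface is $\pi_1$-injective.}
Let $W$ be the right-angled Coxeter group with one involution $s_F$ for each face of $Q$, where $s_F$ and $s_{F'}$ commute if $F$ and $F'$ are adjacent. Let $\widetilde M$ be the quotient of $Q\times W$ by $(x,g)\sim(x,gs_F)$ for $x\in F$. The stabilizer of a point is conjugate to a subgroup generated by at most three commuting generators. Such a subgroup injects into $\Z_2^f$, so the natural map $\widetilde M\to M$ is a covering.

A component of the preimage of $\Sigma$ consists of copies of $D$ indexed by a coset of the subgroup $W_D$ generated by the faces that $\partial D$ meets. This subgroup is the Coxeter group of the subgraph induced by those faces~\cite[Theorem 4.1.6]{Dav}, which is a $q$-cycle. So $W_D$ is the reflection group of a right-angled hyperbolic $q$-gon, and the component is the hyperbolic plane tiled by such polygons. It follows that the components of $\Sigma$ have negative Euler characteristic. Moreover, a loop in $\Sigma$ that is trivial in $M$ lifts to a loop in one of these planes, and so is trivial in $\Sigma$.

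\emph{The double is covered by $M(Q\cut D)$.}
Label each piece of a face $F$ by $e_F\in\Z_2^{f+1}$, and label both copies of $D$ by the extra basis vector. Gluing $2^{f+1}$ copies of $Q\cut D$ according to these labels gives exactly $\mathcal D(M\cut\Sigma)$. The labels define a surjection $\Z_2^{f'}\to\Z_2^{f+1}$, and faces that meet at a point have distinct labels. So the surjection induces a covering $M(Q\cut D)\to\mathcal D(M\cut\Sigma)$ of degree $2^{f'-f-1}$.

\emph{Conclusion.}
Since $Q\cut D$ is good, $\mathcal D(M\cut\Sigma)$ is aspherical, and so is its retract $M\cut\Sigma$. Since $\Sigma$ is $\pi_1$-injective, $M$ is aspherical. By Fact~\ref{fact:norm}(a) and Lemma~\ref{lem:jsj},
\[
\V(Q\cut D)=\frac{\|\mathcal D(M\cut\Sigma)\|}{2^{f+1}}\le\frac{\|M\|}{2^f}=\V(Q).\qedhere
\]
\end{proof}

\section{Bounding the Split Bound by the Optimal Cost}\label{sec:lower}

\paragraph*{Proof plan.}
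We construct faced manifolds $Q_0,\dots,Q_m$ and show that
\[
|G_m|/5\;\le\;\V(Q_m)\;\le\;\cdots\;\le\;\V(Q_0)\;=\;O(\OPT(X)+n).
\]

\subsection{Clean disks have large volume}

Let $G$ be a clean disk with boundary $(b_1,\dots,b_s)$. We close it up with a \emph{cap}: add a ring $(d_1,\dots,d_s)$ with $d_i$ adjacent to $b_i$ and $b_{i+1}$, and an apex adjacent to every $d_i$. This gives a triangulated sphere $\widehat G$. Let $B(G)$ be the 3-ball whose boundary is divided into faces dually to $\widehat G$, with one face for each vertex.

\begin{lemma}\label{lem:large}
If $G$ is clean, then $B(G)$ is good and $\V(B(G))\ge|G|/5$.
\end{lemma}

\begin{proof}
By (C1), boundary vertices have degree at least $3$ in $G$. So the vertices of degree $4$ in $\widehat G$ are exactly the cusps of $G$. Every 3-cycle that uses the cap is a face.

No induced 4-cycle uses the cap. Such a cycle cannot contain the apex or exactly three ring vertices, since no vertex of $G$ is adjacent to two non-consecutive ring vertices. It cannot contain four, since $s\ge5$. It cannot contain a ring vertex between two vertices of $G$, since those two are adjacent. The remaining possibility is $(b_i,d_i,d_{i+1},b_{i+2})$, which (C1) excludes. So (C2), (C3) and Lemma~\ref{lem:cusp}(a) hold in $\widehat G$.

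Delete the cusps from $\widehat G$. This leaves a sphere divided into triangles and quadrilaterals, each bounded by an induced cycle. Two of these cells cannot share two non-adjacent vertices, as two cusps would then lie on an induced 4-cycle. So any two cells meet in at most a vertex or an edge, and the graph and its dual are 3-connected. Let $\mathcal P$ be the dual decomposition. It has at least $2s+1\ge11$ faces, and we check the two conditions of Theorem~\ref{thm:andreev}.
\begin{itemize}
\item[(i)] Let $y,y',y''$ be a path such that $y$ and $y''$ lie on a common cell. We must show that all three do. If $y,y''$ are adjacent, this is (C2). Otherwise they are opposite neighbors of a cusp $z$. The cycle $(y,y',y'',z)$ is not induced, so $y'$ is in the link of $z$ as well.
\item[(ii)] A 4-cycle with a chord has two edges on a triangle, by (C2). A 4-cycle without a chord bounds a quadrilateral, by (C3).
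\end{itemize}
Each quadrilateral replaces four triangles of $\widehat G$, so $N_3+4N_4=2|\widehat G|-4\ge2|G|+8$. Thus $\mathcal P$ is a right-angled polyhedron of volume $V\ge v_8|G|/16$.

The ball $B(G)$ is $\mathcal P$ with its ideal vertices truncated, and the truncation faces are those of the cusps. Let $f$ be the number of faces of $B(G)$. The copies of the cusp faces form tori in $M(B(G))$. Cutting along these tori leaves the compact cores of complete hyperbolic manifolds, tiled by $2^f$ copies of $\mathcal P$ in total. The cores are aspherical and have $\pi_1$-injective boundary. So $B(G)$ is good, and Fact~\ref{fact:norm} gives $\V(B(G))=V/v_3\ge|G|/5$.
\end{proof}

\subsection{The manifold of an access sequence}

Take a convex polygon whose corners are the boundary vertices of $G_0$, in order. Remove a small round neighborhood of each corner, and call the result $\Pi$. Distinct diagonals have distinct endpoints on $\partial\Pi$. The midpoints of the polygon's sides divide $\partial\Pi$ into arcs, one for each corner.

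We identify $B(G_0)$ with $\Pi\times[0,m+1]$. The face of a boundary vertex is the vertical strip over its arc, the diagonal $ab$ divides the bottom into the faces $c$ and $c'$, and the cap occupies the top.

Let $\gamma_t$ be the diagonal from $u_t$ to $X_t$, placed at height $t$. The \emph{$t$-th tunnel} is a thin open tube around $\gamma_t$. Let $Q_0$ be $B(G_0)$ with all $m$ tunnels removed. The annulus around each tunnel is one new face.

\begin{lemma}\label{lem:small}
$\V(Q_0)=O(\OPT(X)+n)$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:norm}(a), it suffices to triangulate $Q_0$ with $O(\OPT(X)+n)$ tetrahedra so that every face is a subcomplex.

\emph{From rotations to flips.}
BSTs on $[n]$ correspond to triangulations of the polygon $(a,1,\dots,n,b)$. Rotations correspond to flips of diagonals, and $x$ is the root exactly when $axb$ is a triangle~\cite{STT}. Take an optimal execution. When its pointer visits $X_t$, rotate $X_t$ to the root and then undo these rotations. The depth of $X_t$ at that moment is at most the cost of the access, so there are $O(\OPT(X))$ rotations in all.

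On the other side of $ab$, keep a BST on $u_0,\dots,u_{m+1}$. Starting from a path, one rotation per access makes $u_t$ the root at access $t$. When $X_t$ and $u_t$ are both roots, flip $ab$ to $u_tX_t$ and then back. We obtain a sequence of $R=O(\OPT(X))$ flips of the whole polygon. Schedule them at distinct non-integer heights, so that $ab$ is present at height $0$ and $u_tX_t$ is present at height $t$.

\emph{From flips to cells.}
For each diagonal $e$ and each maximal interval $I$ of heights at which it is present, insert the vertical rectangle $e\times I$. For each flip, insert its truncated quadrilateral horizontally at its height. These pieces divide $\Pi\times[0,m+1]$ into prisms over truncated triangles. Subdivide the sides of the prisms along the edges of all prisms, the edges of $B(G_0)$, and the arcs $\gamma_t$. We draw the ring of the cap close to $\partial\Pi$, so that the edges of the cap cross each diagonal twice.

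The result is a regular cell complex. Each flip and each $\gamma_t$ contributes $O(1)$ vertices, and the top and bottom contribute $O(n+m)$. Each vertex lies in $O(1)$ cells, because the flips have distinct heights and the diagonals have distinct endpoints. So the barycentric subdivision has $O(R+n+m)$ tetrahedra. Subdivide twice more and remove the open stars of the arcs $\gamma_t$. This triangulates $Q_0$ and multiplies the count by at most a constant.
\end{proof}

\subsection{Splitting is cutting}

\begin{lemma}\label{lem:peel}
There are faced manifolds $Q_1,\dots,Q_m$ such that each $Q_t$ is $Q_{t-1}$ cut along an admissible disk, and $Q_m=B(G_m)$.
\end{lemma}

\begin{proof}
We maintain the following invariant. There is an identification of $B(G_t)$ with $\Pi\times[0,m+1]$, whose faces agree with those of $B(G_0)$ above height $t+\frac12$, such that $Q_t$ is this ball minus tunnels $t+1,\dots,m$. This holds for $t=0$. Suppose that it holds for $t-1$, and let $P_t=(u_t,p_1,\dots,p_k,X_t)$.

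Draw a simple arc $\alpha$ on the boundary of the ball, joining the ends of $\gamma_t$ and visiting the faces of $P_t$ in order. It avoids the cap. Since the side faces are vertical strips above height $t-\frac12$, we can keep $\alpha$ below height $t+\frac14$.

The arc $\gamma_t$ is unknotted in the ball $K=\Pi\times[0,t+\frac12]$, and any two simple arcs with the same endpoints on the sphere $\partial K$ are isotopic. So $\gamma_t\cup\alpha$ bounds a disk whose interior lies inside $K$. This disk misses the later tunnels. Let $D$ be its part outside tunnel $t$.

The boundary of $D$ passes through the tunnel face and then through $u_t,p_1,\dots,p_k,X_t$. These are $k+3\ge5$ distinct faces. They form an induced cycle, since $P_t$ is induced in $\widehat G_{t-1}$ and the tunnel face is adjacent only to $u_t$ and $X_t$. So $D$ is admissible.

Let $Q_t=Q_{t-1}\cut D$. Tunnel $t$ and a neighborhood of $D$ together form a ball that meets $\partial K$ in a disk around $\alpha$. Removing it from $K$ leaves a ball, which we identify with $K$ by a homeomorphism that is the identity near $\Pi\times\{t+\frac12\}$. On the boundary, each face $p_i$ is cut in two, and three faces appear in the slit. Two are the copies of $D$, each adjacent to $u_t$, $X_t$ and the half-faces on its side. The third is the opened tunnel face, adjacent to $u_t$, $X_t$ and both copies of $D$. These are $w^L$, $w^R$ and $r$. So the faces are now dual to $\widehat G_t$, and the invariant holds for $t$.
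\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
The disk $G_m$ is clean, so by Lemma~\ref{lem:large}, $Q_m=B(G_m)$ is good and $\V(Q_m)\ge|G_m|/5$. Apply Theorem~\ref{thm:cut} to the cuts of Lemma~\ref{lem:peel} in reverse order. It shows that each $Q_{t-1}$ is good and that $\V(Q_{t-1})\ge\V(Q_t)$. By Lemma~\ref{lem:small},
\begin{equation}\label{eq:size}
\Split(X)\le|G_m|\le5\,\V(Q_0)=O(\OPT(X)+n).
\end{equation}
This proves the theorem.
\end{proof}

\section{From the Split Bound to Search Trees}\label{sec:alg}

\subsection{Encoding the paths}

Consider a path $P=(u_t,p_1,\dots,p_k,x)$ in $G_{t-1}$. At $p_i$, suppose that the outgoing edge comes $\lambda_i$ positions after the incoming edge in clockwise order, and $\rho_i$ positions after it in counterclockwise order. Then $\lambda_i+\rho_i=\deg p_i$. Let $\delta_i=\min(\lambda_i,\rho_i)$.

We encode $P$ as follows. Two bits select $p_1$ among the three neighbors of $u_t$. For each $i$ we write a $1$, a bit for the direction, and the Elias gamma code of $\delta_i$. We end with a $0$. Given $G_{t-1}$, this is a prefix-free code for paths from $u_t$, with lengths
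\[
L(P)=3+\sum_{i=1}^k\bigl(3+2\lfloor\log\delta_i\rfloor\bigr)\le3+4\sum_{i=1}^k\sqrt{\delta_i}.
\]

\begin{lemma}\label{lem:code}
$\sum_{t=1}^m L(P_t)=O(\OPT(X)+n)$.
\end{lemma}

\begin{proof}
Let $\Phi(G)=\sum_v\sqrt{\deg v}$. Splitting replaces $p_i$ by two vertices of degrees $\lambda_i+2$ and $\rho_i+2$, and no other degree decreases. Since
\[
\sqrt{\lambda_i}+\sqrt{\rho_i}-\sqrt{\lambda_i+\rho_i}\ge(2-\sqrt2)\sqrt{\delta_i}\ge\tfrac12\sqrt{\delta_i},
\]
we have $L(P_t)\le3+8(\Phi(G_t)-\Phi(G_{t-1}))$. By planarity, $\Phi(G_m)\le6|G_m|$. So the sum is at most $3m+48|G_m|$, and the claim follows from~\eqref{eq:size}.
\end{proof}

\subsection{Search-optimality}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Divide the accesses into phases of length $n$. Each phase starts from a fresh copy of $G_0$, built with $m=n$. The $t$-th step of a phase is as follows.
\begin{enumerate}
\item In $G_{t-1}$, compute a tight path $P_x$ from $u_t$ to every key $x$.
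\item Give $x$ the weight $2^{-\min(L(P_x),\lceil\log n\rceil)}$.
\item Build $T_t$ by placing a weighted median at the root and recursing on both sides, as in~\cite{Meh}.
\item When $X_t$ arrives, split along $P_{X_t}$ to obtain $G_t$.
\end{enumerate}

\emph{Search cost.}
By Kraft's inequality the total weight is at most $2$. A subtree rooted at depth $d$ therefore has weight at most $2^{2-d}$, so $\operatorname{depth}_{T_t}(x)\le L(P_x)+2$. By Lemma~\ref{lem:code}, a phase $X^{(j)}$ has search cost $O(\OPT(X^{(j)})+n)$. For an incomplete last phase, we pad it in the analysis by repeating its last key, which adds $O(n)$ to its optimal cost. Restricting an optimal execution to each phase shows that $\sum_j\OPT(X^{(j)})\le\OPT(X)$. There are $\lceil m/n\rceil$ phases, so the total is $O(\OPT(X)+m+n)=O(\OPT(X)+n)$.

\emph{Running time.}
By~\eqref{eq:size}, the graph has $O(n\log n)$ vertices throughout a phase. Step 1 is a breadth-first search that never continues out of an ear other than $u_t$. Each vertex picks a parent in the previous layer so as to maximize the number of cusps on its path. After numbering the edges around each vertex, we compute the lengths $L(P_x)$ in one pass down this tree. These computations and Step 4 take time linear in the size of the graph. The weights have $O(\log n)$ bits, so Step 3 takes $O(n\log n)$ time using prefix sums and binary search.
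\end{proof}

\subsection{Sorting}

An insertion sort does not know the final ranks of its elements, so it cannot build the graphs $G_t$. We show that a compressed version of them depends only on the relative order of the elements seen so far.

\begin{proof}[Proof of Theorem~\ref{thm:sort}]
Let $X_t=4\pi_t$, over the keys $[4n+3]$. The unused keys can hang below the others, so $\OPT(X)\le\OPT(\pi)$.

In $G_{t-1}$, every key that has not been accessed is still an ear. These keys form $t$ \emph{runs} along the boundary, one for each gap determined by the first $t-1$ elements. Each run has at least three keys, and $X_t$ has at least three keys of its run on either side. Consecutive ears have the same non-boundary neighbor, so each run is attached to a single vertex, its \emph{hub}.

Let $H_{t-1}$ be $G_{t-1}$ with every run shortened to three ears. A hub has degree at least $5$ in both graphs, so the two graphs have the same cusps. A tight path from $u_t$ to a hub uses no vertex of a run, so these paths are the same in both graphs. Finally, the tight paths to a vertex strictly inside a run are exactly the tight paths to its hub, extended by one edge.

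The algorithm stores $H_{t-1}$. For each gap it computes a tight path to the middle ear of its run, together with the code length $L$ of that path in $H_{t-1}$. It builds a search tree on the gaps as in Steps 2 and 3 above. Two comparisons decide whether the new element lies to the left of a gap, inside it, or to its right. So the correct gap is found with at most $2(L+2)$ comparisons. The algorithm then lengthens the run of this gap to seven ears and splits along the path to the middle one. The result is $H_t$, where $P_t$ is the corresponding tight path in $G_{t-1}$.

Shortening runs does not increase any $\lambda_i$ or $\rho_i$, so $L\le L(P_t)$. By Lemma~\ref{lem:code}, the number of comparisons is $O(\OPT(X)+n)=O(\OPT(\pi))$. As before, each insertion takes $O(n\log n)$ time.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:jsj}}\label{app}

By geometrization, $M$ is irreducible, and there is a union $T$ of disjoint $\pi_1$-injective tori that cuts $M$ into pieces $M_i$, each hyperbolic or Seifert fibered. By Fact~\ref{fact:norm}(c), $\|M\|=\sum_i\|M_i\|$.

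Isotope $\Sigma$ to meet $T$ transversally in as few circles as possible. By the usual innermost-disk argument, these circles are essential in both surfaces. So every component of $\Sigma_i:=\Sigma\cap M_i$ is $\pi_1$-injective and is not a sphere, disk or torus. No component is a boundary-parallel annulus, since pushing an outermost one across $T$ would remove two circles.

Let $E_i=\mathcal D(M_i\cut\Sigma_i)$. If $M_i$ is hyperbolic, then $\|E_i\|\le2\|M_i\|$ by Theorem~\ref{thm:ast}. If $M_i$ is Seifert fibered, then $\Sigma_i$ is isotopic to a vertical or a horizontal surface~\cite[Section 1.2]{Hat}. In the vertical case the fibration doubles to a Seifert fibration of $E_i$. In the horizontal case $M_i\cut\Sigma_i$ is a union of interval bundles, so $E_i$ is a union of circle bundles. In both cases $\|E_i\|=0$.

The surface $\Sigma$ cuts $T$ into annuli and tori. Their doubles are disjoint tori in $\mathcal D(M\cut\Sigma)$, and cutting along these gives the manifolds $E_i$. By Fact~\ref{fact:norm}(c),
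\[
\|\mathcal D(M\cut\Sigma)\|\le\sum_i\|E_i\|\le2\sum_i\|M_i\|=2\|M\|.
\]
This proves the lemma.\qed

\end{document}
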